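\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Gm}{\widehat{\mathbb{G}}_m}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spf}{Spf}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

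\begin{document}
\title{Mordell--Lang on the $p$-adic formal ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Mordell--Lang statement is known to fail for closed formal subschemes $X$ of a $p$-divisible formal group. We prove that it holds up to a power of a logarithm. The points of $X$ in the divisible hull of a finitely generated group $\Gamma$ whose coefficients have height at most $H$ lie on $O((\log H)^\kappa)$ translates of formal subgroups contained in $X$. There is no hypothesis on $X$ or on the formal group, the bound is uniform over groups $\Gamma$ with a given number of generators and field of definition, and a power of $\log H$ is necessary. The main ingredient is a polynomial B\'ezout bound for an arbitrary bounded power series along an algebraic curve in the Lie algebra. We deduce that the classical weights of any Hida family lie on polylogarithmically many linear families contained in its support.
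\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a subvariety of a complex semi-abelian variety and let $\Gamma^{div}$ be the divisible hull of a finitely generated subgroup $\Gamma$. The Mordell--Lang theorem asserts that $V\cap\Gamma^{div}$ is covered by finitely many translates of algebraic subgroups, each contained in $V$. It is due to Laurent \cite{Laurent} for tori and, after work of Faltings, Hindry, Raynaud and Vojta, to McQuillan \cite{McQuillan} in general.

The weight spaces of $p$-adic families of automorphic forms lead to the same problem for a closed formal subscheme $X$ of a $p$-divisible formal group $\cF$. For torsion points there are positive results of Monsky \cite{Monsky}, Berger \cite{Berger} and Serban \cite{SerbanMM}. In \cite{Serban}, Serban treated division points of unbounded order, but showed that the full statement is false: a formal curve which is not a translate of a subgroup can contain infinitely many points of $\Gamma$. His construction adapts an example from dynamics \cite{BGKT}. He then asked whether such points must at least be sparse \cite[\S2.3]{Serban}. We answer this question by proving a quantitative form of the full Mordell--Lang statement.

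Let $K$ be a finite extension of $\Q_p$ with ring of integers $R$, and let $\cF=\Spf R[[T_1,\dots,T_n]]$ be a $p$-divisible commutative formal group of height $h$. We call a translate of a $p$-divisible formal subgroup a \emph{coset} (see \S\ref{sec:notation}); points are cosets. Given generators $\gamma_1,\dots,\gamma_r\in\cF(K)$ of a group $\Gamma$, put
\[
\Gamma^{div}(H)=\Big\{x\in\cF(\Cp):\ \log x=\sum_{i=1}^r k_i\log\gamma_i\ \text{ for some }k\in\Q^r\text{ of height}\le H\Big\}.
\]
Here the height of $k$ is the largest absolute value of a numerator or denominator of the $k_i$. Each of these sets is stable under translation by all torsion points, and their union is $\Gamma^{div}$.

\begin{theorem}\label{thm:main}
Let $X\hookrightarrow\cF$ be a closed formal subscheme over $R$ and let $r\ge1$. There are constants $c=c(\cF,X,r)$ and $\kappa=\kappa(h,r)$ such that, for all $\gamma_1,\dots,\gamma_r\in\cF(K)$ and all $H\ge3$, the set $X\cap\Gamma^{div}(H)$ is covered by at most
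\[
c\,(\log H)^\kappa
\]
cosets, each of which is contained in $X$.
\end{theorem}

This determines the number of points of $\Gamma$ on $X$ up to a logarithmic factor.

\begin{corollary}\label{cor:count}
Suppose that $\Sigma=\{k\in\Z^r:\sum_i[k_i]\gamma_i\in X\}$ is nonempty, and let $a$ be the largest rank of a subgroup of $\Z^r$ having a translate inside $\Sigma$. Then, as $H\to\infty$,
\[
H^a\ll\#\big(\Sigma\cap[-H,H]^r\big)\ll H^a(\log H)^\kappa.
\]
In particular, either $\Sigma$ contains an infinite arithmetic progression, or it has $O((\log H)^\kappa)$ elements of size at most $H$.
\end{corollary}

A denser version of Serban's example shows that only the constants in Theorem \ref{thm:main} can be improved.

\begin{prop}\label{prop:sharp}
Let $\cG$ be a one-dimensional $p$-divisible formal group over $\Z_p$ and let $s\ge1$. There are a closed formal subscheme $X\hookrightarrow\cG^{2s}$ containing no coset of positive dimension and a group $\Gamma\subset\cG^{2s}(\Q_p)$ on $2s$ generators such that $\#(X\cap\Gamma^{div}(H))\gg(\log H)^s$.
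\end{prop}

The closest earlier results are the $p$-adic Pila--Wilkie theorems of Cluckers--Comte--Loeser \cite{CCL} and Binyamini--Kato \cite{BK}. They bound the rational points of an analytic set outside its algebraic part by $O(H^\varepsilon)$. Polylogarithmic bounds, as in Wilkie's conjecture, require control of intersections with algebraic varieties of growing degree. In \cite{BN,BNZ,BCN} this control comes from differential equations. Our power series need not satisfy any such equation, and we show that boundedness of their coefficients is enough.

\begin{theorem}\label{thm:bezoutintro}
Let $f\in R[[T_1,\dots,T_n]]$. There are constants $c=c(\cF,f)$ and $\kappa=\kappa(h)$ such that, for every geometrically irreducible curve $C\subset\Aff^n_K$ of degree $D$ and every $m\ge0$, the function $f$ has at most $c(Dp^m)^\kappa$ isolated zeros on
\[
\{x\in\cF(\Cp):\ \log x\in C,\ |\log x|\le p^m\}.
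\]
\end{theorem}

The idea is to follow $C$ out to a radius which is a fixed power of $D$. There the covering $\log$ has large monodromy at every Gauss point of $C$. The absolute value of $f$ is constant on monodromy orbits, and this makes it comparable to the absolute values of functions on proper quotients of $\cF$. Jensen's formula then allows an induction on $h$. The same comparison shows that the algebraic part of $\log X$ comes from cosets. We conclude with the determinant method of Bombieri and Pila \cite{BP}, in the form based on Weierstrass preparation and Noether normalization developed in \cite{BN,BK}. Division points are handled by the Galois-theoretic argument of Boxall and Voloch, as in \cite{Serban}.

In Section \ref{sec:families} we turn to Hida families. Serban proposed two steps for showing that a family has few classical points: prove that many classical weights force a translate of a formal subtorus into the support, and then exclude such translates. Our results supply the first step in every dimension, with ``many'' meaning more than a power of $\log H$.

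\begin{corollary}\label{cor:weightsintro}
Let $\cZ$ be a geometrically irreducible component, of dimension $d$, of the support in weight space of a Hida family. There is a constant $\kappa$ with the following properties.
\begin{enumerate}
\item The classical weights on $\cZ$ have $O((\log H)^\kappa)$ distinct algebraic parts of size at most $H$, unless $\cZ$ contains a coset whose locally algebraic points realize an infinite arithmetic progression of algebraic parts.
\item They have $O(H^{d-1}(\log H)^\kappa)$ distinct algebraic parts of size at most $H$, unless $\cZ$ is itself the translate of a formal subtorus by a locally algebraic weight.
\end{enumerate}
\end{corollary}

We do not carry out the second step. In particular we do not prove the conjectures of Calegari--Mazur \cite{CM} or Ash--Pollack--Stevens \cite{APS}.

\section{Unlikely intersections with finitely generated groups}

\subsection{Goals and notations}\label{sec:notation}
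We first reduce Theorem \ref{thm:main} to points over a fixed field, then prove the B\'ezout bound, and finally count points.

In this section $K$ may be any complete discretely valued subfield of $\Cp$, with ring of integers $R$, uniformizer $\pi$ and residue field $\FF$. We normalize $|p|=1/p$, use the maximum norm on vectors, and write $\Gal(K)$ for the absolute Galois group. Put $\cO=R[[T_1,\dots,T_n]]$. For a valued extension $\Omega$ of $K$, the set $\cF(\Omega)$ consists of the points of $\Omega^n$ of norm less than $1$, and sums of points are taken in $\cF$. We identify closed formal subschemes with their sets of $\Cp$-points, and their dimension is that of the generic fibre.

We use the functorial exact sequence of \cite[\S2.4]{Tate},
\begin{equation}\label{eq:log}
0\to T_p\cF\otimes\Q_p/\Z_p\to\cF(\Cp)\xrightarrow{\ \log\ }\Cp^n\to0.
\end{equation}
The partial derivatives of $\log$ have coefficients in $R$. Hence $\log$ is an isometric automorphism of the ball $B_0=\{|x|\le p^{-2}\}$, with inverse $\exp$. The affinoids $B_m=[p^m]^{-1}B_0$ exhaust $\cF$, and
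\[
\log:B_m\to\{|w|\le p^{m-2}\}
\]
is finite \'etale of degree $p^{mh}$.

A \emph{quotient map} is a homomorphism $q:\cF\to\cF'$ of $p$-divisible formal groups which is surjective on Tate modules. We allow $\cF'=0$. A \emph{coset} is a fibre of $\cF(\Cp)\to\cF'(\Cp)$ for a quotient map defined over the integers of some complete discretely valued extension of $K$ in $\Cp$. For $\cF=\Gm^n$ the cosets are the translates of formal subtori. The preimage of a coset under a quotient map is a coset.

When $\FF$ is infinite we use two standard facts.
\begin{itemize}
\item[(N)] If $Y$ is a closed analytic subspace of dimension $\delta$ of the closed unit polydisc, then after an invertible $R$-linear change of coordinates the first $\delta$ coordinates define a finite map from $Y$ to the unit $\delta$-polydisc. This is linear Noether normalization modulo $\pi$, followed by Nakayama's lemma.
\item[(G)] If $u_1,\dots,u_N$ lie in a valued extension of $K$, then $|\sum b_iu_i|=\max|u_i|$ for all $b\in R^N$ whose reduction avoids a certain proper subspace of $\FF^N$. One $b$ therefore works for finitely many such tuples at once.
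\end{itemize}

\subsection{Formal subgroups and quotients}
Let $W\ne0$ be a $\Gal(K)$-stable direct summand of $T_p\cF$, and write $W[p^s]\subset\cF[p^s]$ for the $p^s$-torsion of $W\otimes\Q_p/\Z_p$. Let $E_s$ be the image of $\cO$ in the ring of functions on $W[p^s]$. It is a finite flat $R$-algebra with \'etale generic fibre.

\begin{lemma}\label{lem:quotient}
There is a quotient map $q:\cF\to\cF'=\Spf\cO'$ over $R$ with $\ker T_pq=W$. Let $\m'$ be the maximal ideal of $\cO'$. Finitely many elements of $\cO$ which are $\FF$-linearly independent in $\cO/\m'\cO$ are also independent in $E_s/\pi E_s$ for all large $s$.
\end{lemma}

\begin{proof}
By \cite[Proposition 12]{Tate}, a Galois-stable direct summand of a Tate module is the isomorphic image of the Tate module of a $p$-divisible group under a homomorphism over $R$. Applying this to $W$, and to its annihilator in the Tate module of the Cartier dual, we get homomorphisms
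\[
\cG\xrightarrow{\ i\ }\cF\xrightarrow{\ q\ }\cF'
\]
which induce $0\to W\to T_p\cF\to T_p\cF/W\to0$.

The rational Dieudonn\'e module of the special fibre is obtained from the rational Tate module by an exact functor \cite[\S6]{Fontaine}. By the Dieudonn\'e--Manin classification, the sequence of special fibres over $\overline\FF$ is therefore split exact up to isogeny. It follows that $\cG$ and $\cF'$ are connected, and that the kernel of $q$ on the special fibre has dimension $\dim\cF-\dim\cF'$. Since $\cO'$ and $\cO$ are regular, $\cO'\to\cO$ is flat. Thus the coordinate ring $E$ of $\ker q$ is flat over $R$, and $E/\pi E=\cO/\m'\cO$.

The sequence of Lie algebras over $K$ is exact by the Hodge--Tate decomposition. So $q$ is smooth on generic fibres and $E[1/p]$ is reduced. Moreover $(\ker q)(\Cp)=i(\cG(\Cp))$ by \eqref{eq:log}. If $u\in E$ vanishes on every $W[p^s]$, then $u\circ i$ vanishes on every finite flat scheme $\cG[p^s]$, so $u\circ i=0$. Hence $u$ vanishes at all points of $\ker q$, and $u=0$.

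The kernels of the surjections $E\to E_s$ thus decrease and have zero intersection. By Chevalley's lemma they eventually lie in any given power of the maximal ideal of $E$. A finite independent family in $E/\pi E$ stays independent modulo a large power of that ideal, which gives the claim.
\end{proof}

For $f\in\cO^M$ and a vector $c$ of $M$ scalars we write $c\cdot f=\sum c_if_i$.

\begin{lemma}\label{lem:coefficients}
Let $W$ and $q$ be as above and let $f\in\cO^M$. There are finitely many vectors $f_\alpha\in(\cO')^M$, an integer $s$ and a constant $A\ge1$ such that
\begin{equation}\label{eq:coefficients}
A^{-1}\max_\alpha|c\cdot f_\alpha(qx)|\ \le\ \max_{\zeta\in W[p^s]}|c\cdot f(x+\zeta)|\ \le\ \max_\alpha|c\cdot f_\alpha(qx)|
\end{equation}
for every complete valued extension $\Omega$ of $\Cp$, all $x\in\cF(\Omega)$ and all $c\in\Omega^M$.
\end{lemma}

\begin{proof}
Lift a topological $\FF$-basis of $\cO/\m'\cO$ to a sequence $e_0,e_1,\dots$ tending to zero in $\cO$. By successive approximation, $f=\sum_ie_i\,(f_i\circ q)$ with $f_i\in(\cO')^M$. As $\cO'$ is Noetherian, there is an $N$ such that $f_i=\sum_{\alpha\le N}b_{i\alpha}f_\alpha$ for all $i>N$, with $b_{i\alpha}\in\cO'$. Thus
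\[
f=\sum_{\alpha\le N}g_\alpha\,(f_\alpha\circ q),\qquad g_\alpha=e_\alpha+\sum_{i>N}(b_{i\alpha}\circ q)\,e_i.
\]
Since $q$ kills $W[p^s]$, this gives the upper bound for every $s$.

The $g_\alpha$ are independent in $\cO/\m'\cO$, so we may choose $s$ such that they are independent in $E_s/\pi E_s$. The series $g_\alpha(x+T)$ and $g_\alpha(T)$ are congruent modulo the maximal ideal of the valuation ring $\cO_\Omega$. Hence the images of the $g_\alpha(x+T)$ are part of a basis of the free $\cO_\Omega$-module $\cO_\Omega\otimes_RE_s$. For the norm defined by this lattice, the image of $c\cdot f(x+T)$ therefore has norm exactly $\max_\alpha|c\cdot f_\alpha(qx)|$. Finally, evaluation on $W[p^s]$ is an isomorphism $\Cp\otimes_R E_s\to\Cp^{W[p^s]}$. The norm of its inverse is a suitable $A$, independent of $\Omega$, $x$ and $c$.
\end{proof}

\subsection{Backward orbits}
The following reduction refines the proof of \cite[Theorem 2.7]{Serban}.

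\begin{prop}\label{prop:division}
Suppose that $K/\Q_p$ is finite and let $X\hookrightarrow\cF$ be closed. There are a finite extension $L/K$, finitely many quotient maps $q_i:\cF\to\cF_i$ and closed formal subschemes $X_i\hookrightarrow\cF_i$, all defined over the integers of $L$, such that:
\begin{enumerate}
\item $q_i^{-1}(X_i)\subset X$ for every $i$;
\item every $x\in X\cap\cF(K)^{div}$ satisfies $q_i(x)\in X_i(L)$ for some $i$.
\end{enumerate}
\end{prop}

\begin{proof}
We induct on $h$, and for fixed $h$ on $\dim X$, the empty set being trivial. We may replace $K$ by a finite extension, and so assume that $X$ remains irreducible over all finite extensions. Let $U$ be the group of torsion points $\zeta$ with $X+\zeta=X$. It is Galois-stable.

Suppose that $U$ is infinite. Its divisible part is $W\otimes\Q_p/\Z_p$ for a stable direct summand $W\neq0$. Apply Lemma \ref{lem:coefficients} to a vector $f$ of equations of $X$, and let $X'\hookrightarrow\cF'$ be cut out by the entries of the $f_\alpha$. Then $X=q^{-1}(X')$ by \eqref{eq:coefficients}, and we conclude by induction on $h$.

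Suppose that $U$ is finite. Choose $s\ge2$ with $p^{s-1}U=0$, and enlarge $K$ so that $\cF[p^s]\subset\cF(K)$. For $x\in X\cap\cF(K)^{div}$, let $N$ be minimal with $[p^N]x\in\cF(K)$. The points with $N<s$ have bounded degree over $K$, so they all lie in one finite extension. For them we use the identity map.

If $N\ge s$, we argue as in \cite[Lemma 2.2]{Serban}. Put $y=[p^{N-s}]x$ and choose $\sigma\in\Gal(K)$ moving $[p^{N-1}]x$. Then $\sigma y-y$ has exact order $p^s$. If $[p]y'=y$, then
\[
[p](\sigma^py'-y')=\sigma^py-y=[p](\sigma y-y),
\]
so $\sigma^py'-y'$ also has exact order $p^s$. After $N-s$ steps we find a conjugate $x+\zeta$ of $x$ with $\zeta$ of exact order $p^s$. Hence $x\in X\cap(X-\zeta)$. There are finitely many such $\zeta$ and none lies in $U$, so these intersections have smaller dimension than $X$. We conclude by induction.
\end{proof}

\subsection{Algebraic curves: a B\'ezout theorem for the formal ball}\label{sec:bezout}
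Throughout this subsection we assume that
\begin{equation}\label{eq:K}
\FF=\overline{\FF}_p\qquad\text{and}\qquad\cF[p^2]\subset\cF(K).
\end{equation}
This can be arranged by enlarging $K$. The image $G$ of $\Gal(K)$ in $\End(T_p\cF)$ then lies in $1+p^2\End(T_p\cF)$. Let $\cK$ be the completion of $K(t)$ for the Gauss norm with $|t|=1$. Fix an algebraic closure $\overline\cK\supset\overline K$, with completion $\Omega$.

\begin{defn}
A point $x\in\cF(\overline\cK)$ is \emph{$(D,\rho)$-generic} if the coordinates of $\log x$ lie in an extension of $\cK$ of degree at most $D$, and some $R$-linear combination of them equals $\beta t$ with $\beta\in K$ and $|\beta|=\rho$.
\end{defn}

\begin{lemma}\label{lem:monodromy}
There is a constant $A_0$, depending only on $\cF$ and $K$, with the following property. The $\Gal(\cK)$-orbit of a $(D,\rho)$-generic point $x$ contains $x+U$, for a finite $G$-stable group $U\subset\cF[p^\infty]$ of exponent at least $\rho/(A_0D^{h^2+1})$.
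\end{lemma}

\begin{proof}
Let $\cL=\cK(\log x)$. For $\tau\in\Gal(\cL)$ the point $\tau x-x$ is torsion. The map $\sigma\mapsto\sigma x-x$ is therefore a homomorphism on $\Gal(\cL\overline K)$. Let $U_0$ be its image, a finite group, and let $p^a$ be its exponent. For $\sigma$ and $\tau$ as above,
\[
\tau\sigma\tau^{-1}x-x=\tau(\sigma x-x).
\]
So $U_0$ is stable under the image $G'$ of $\Gal(\cL)$ in $G$. Since $K$ is algebraically closed in $\cK$, we have $[G:G']\le D$.

\emph{Step 1: $p^a\ge\rho/D$.} Let $\cK_1$ be the closure of $\Cp(t)$ in $\Omega$ and put $\cL_1=\cL\cK_1$, an extension of $\cK_1$ of degree $d\le D$. We bound the derivation $\partial=d/dt$ on $\cL_1$; estimates of this kind go back to \cite{DR}.

By the Grauert--Remmert stability theorem \cite[\S3.6.2, \S5.3.2]{BGR}, finite extensions of $\cK_1$ have no defect. Its value group is divisible, so the residue extension of $\cL_1/\cK_1$ has degree $d$. That extension is simple, because $\overline\FF_p(t)$ has degree $p$ over its $p$-th powers. Lifting a generator gives $\theta\in\cL_1$ such that $1,\theta,\dots,\theta^{d-1}$ is an orthonormal basis over $\cK_1$. The minimal polynomial $P$ of $\theta$ has integral coefficients, and orthonormality gives $|P'(\theta)|\ge|d|\ge1/D$. As $\partial$ has norm at most $1$ on $\cK_1$, differentiating $P(\theta)=0$ yields $|\partial\theta|\le D$. Consequently $|\partial u|\le D$ for all $u\in\cL_1$ with $|u|\le1$.

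The point $y=[p^a]x$ has coordinates in $\cL\overline K\subset\cL_1$. The Jacobian matrix of $\log$ has coefficients in $R$, so the chain rule gives
\[
p^{-a}\rho\le|p^a\,\partial\log x|=|\partial\log y|\le|\partial y|\le D.
\]

\emph{Step 2: $p^b\Z_p[G]\subset\Z_p[G']$ for some $b\ge0$ with $p^b\le A_0D^{h^2}$.} These algebras are formed inside $\End(T_p\cF)$. Choose, independently of $G'$, finitely many $g_i\in G$ whose logarithms generate the algebra $\Q_p[G]$. The words of length at most $h^2$ in the $\log g_i$ span it. Their $\Z_p$-span therefore contains $p^{b_0}\Z_p[G]$ for some $b_0\ge0$.

Let $p^e$ be the largest power of $p$ not exceeding $D$. Since $G$ is pro-$p$, we have $g_i^{p^e}\in G'$. Put $N=g_i^{p^e}-1$. By Cayley--Hamilton, $N^j\in p^{2\lfloor j/h\rfloor}\Z_p[N]$ for all $j$. Hence
\[
p^e\log g_i=\log(1+N)\in p^{-b_1}\Z_p[G'],
\]
where $b_1\ge0$ depends only on $p$ and $h$. We may take $b=b_0+h^2(e+b_1)$.

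Now $U=p^b\Z_p[G]\,U_0$ is $G$-stable, is contained in $U_0$, and has exponent at least $p^{a-b}$.
\end{proof}

The compactness argument in the next proof is in the spirit of \cite{Monsky}.

\begin{prop}\label{prop:compare}
Let $\cF\ne0$ and $f\in\cO^M$. There are quotient maps $q_j:\cF\to\cF_j=\Spf\cO_j$ over $R$, for $1\le j\le J$, onto groups of height less than $h$, finitely many vectors $f_{j\alpha}\in\cO_j^M$, and a constant $A\ge1$, such that the quantities
\[
N_j(c,x)=\max_\alpha|c\cdot f_{j\alpha}(q_jx)|\qquad(c\in K^M,\ x\in\cF(\Omega))
\]
have the following properties.
\begin{enumerate}
\item For all $j$, $c$ and $x$ we have $|c\cdot f(x)|\le N_j(c,x)$.
\item If $x$ is $(D,\rho)$-generic and $\rho\ge AD^{h^2+1}$, then there is a $j$ such that $N_j(c,x)\le A\,|c\cdot f(x)|$ for all $c$.
\end{enumerate}
\end{prop}

\begin{proof}
The $G$-stable subgroups $U$ of $\cF[p^\infty]$ form a profinite space, by means of the maps $U\mapsto U\cap\cF[p^i]$. Finite subgroups are isolated points. For each stable direct summand $W\ne0$, let $s(W)$ be the integer given by Lemma \ref{lem:coefficients}. The open sets $\{U:U\supset W[p^{s(W)}]\}$ contain all the infinite subgroups. By compactness, finitely many of them, attached to $W_1,\dots,W_J$, contain all but finitely many $U$, and the exceptions are finite groups. So every stable subgroup of large enough exponent contains some $W_j[p^{s(W_j)}]$.

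Take the $q_j$ and $f_{j\alpha}$ attached to the $W_j$ by Lemma \ref{lem:coefficients}. Then (1) holds. If $A$ is large and $x$ is as in (2), Lemma \ref{lem:monodromy} shows that the Galois orbit of $x$ contains $x+W_j[p^{s(W_j)}]$ for some $j$. As $c\cdot f$ is defined over $K$, its absolute value is constant on this orbit. Now (2) follows from the lower bound in \eqref{eq:coefficients}.
\end{proof}

Let $C$ be a smooth connected affine curve over $K$ and $w:C\to\Aff^n$ a morphism. We say that $w$ has \emph{degree at most $D$}, where $D\geq 1$, if $[K(C):K(\lambda)]\le D$ for every $K$-linear combination $\lambda$ of the coordinates of $w$ which is transcendental over $K$. Put
\[
Z_m(C,w)=\{(P,x)\in C^{an}\times B_m:\ w(P)=\log x\}.
\]
This is a smooth analytic curve, \'etale over $C^{an}$. Zeros are always counted over $\Cp$ and with multiplicity. Theorem \ref{thm:bezoutintro} follows by applying the next result to the normalization of the given curve.

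\begin{theorem}\label{thm:bezout}
For $f\in\cO^M$ there are constants $c_0=c_0(\cF,f)$ and $\kappa_0=\kappa_0(h)$ such that, for every $(C,w)$ of degree at most $D$, every $m\ge0$ and every $c\in K^M$, the function $c\cdot f(x)$ has at most $c_0(Dp^m)^{\kappa_0}$ isolated zeros on $Z_m(C,w)$.
\end{theorem}

\begin{proof}
We induct on $h$. If $w$ has finite image, then $x$ is locally constant and there are no isolated zeros. This covers $h=0$. Otherwise we enlarge $C$ to the normalization of $K[w]$ in $K(C)$, so that $w$ is finite.

Take the data of Proposition \ref{prop:compare}. Increasing $m$, at the cost of multiplying $p^m$ by $O(D^{h^2+1})$, we may assume that
\[
\rho_1:=p^{m-2}\ge AD^{h^2+1}.
\]
Put $\rho_2=p\rho_1$. By (N) there is an $R$-linear combination $\lambda$ of the coordinates of $w$ such that
\[
\lambda:Z_{m+1}(C,w)\to\{|\lambda|\le\rho_2\}
\]
is finite. Its degree is at most $Dp^{(m+1)h}$.

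Let $Z$ be a connected component of $Z_{m+1}(C,w)$, of degree $e_Z$ over this disc. Its ring of functions $\cO(Z)$ is a domain. For $i=1,2$, embed the ring of the disc in $\cK$ by $\lambda\mapsto p^{3-m-i}t$. This induces the Gauss norm of radius $\rho_i$. The embedding has exactly $e_Z$ extensions
\[
\iota:\cO(Z)\hookrightarrow\overline\cK,
\]
which form a set $I_i(Z)$. Each $\iota\in I_i(Z)$ sends the coordinates of $x$ to those of a $(D,\rho_i)$-generic point $x_\iota$.

For nonzero $u\in\cO(Z)$, let $\nu_i(u)$ be its number of zeros with $|\lambda|\le\rho_i$, and put
\[
J_i(u)=\sum_{\iota\in I_i(Z)}\log_p|\iota(u)|,
\]
where $\log_p$ is the real logarithm to base $p$. The norm of $u$ down to the disc has Gauss norm $p^{J_i(u)}$ at radius $\rho_i$, and it has $\nu_i(u)$ zeros in the closed disc of that radius. Its Newton polygon gives
\begin{equation}\label{eq:jensen}
\nu_1(u)\le J_2(u)-J_1(u)\le\nu_2(u).
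\end{equation}

There are finitely many $\iota$ in all, as $Z$ and $i$ vary. By (G) we may choose $R$-linear combinations $g_j$ of the functions $c\cdot f_{j\alpha}(q_jx)$ such that $|\iota(g_j)|=N_j(c,x_\iota)$ for every $\iota$. Put $g=\prod_jg_j$. Again by (G), there is an $R$-linear combination $u$ of the products $\prod_{l\ne j}g_l$ such that
\[
|\iota(u)|=\max_j\prod_{l\ne j}|\iota(g_l)|,\qquad\text{and hence}\qquad|\iota(g)|=|\iota(u)|\min_j|\iota(g_j)|,
\]
for every $\iota$. Write $\phi=c\cdot f(x)$. Proposition \ref{prop:compare} now gives
\[
A^{-1}|\iota(g)|\le|\iota(\phi u)|\le|\iota(g)|.
\]

Suppose that $\phi$ is not identically zero on $Z$. By Proposition \ref{prop:compare}(1), neither are the $g_j$, and so neither is $u$. Using \eqref{eq:jensen} twice,
\begin{align*}
\nu_1(\phi)\le\nu_1(\phi u)&\le J_2(\phi u)-J_1(\phi u)\\
&\le J_2(g)-J_1(g)+e_Z\log_pA\ \le\ \sum_j\nu_2(g_j)+e_Z\log_pA.
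\end{align*}
Every isolated zero of $\phi$ on $Z_m(C,w)$ lies on such a $Z$ and has $|\lambda|\le\rho_1$. It remains to bound the number of isolated zeros of $g_j$ on $Z_{m+1}(C,w)$.

The morphism $w_j=\Lie(q_j)\circ w$ has degree at most $D$. The map $q_j$ induces an \'etale map from $Z_{m+1}(C,w)$ to the curve $Z_{m+1}(C,w_j)$ formed with $\cF_j$, and its fibres have at most $p^{(m+1)h}$ points. The function $g_j$ is the pullback of a $K$-linear combination of the entries of the $f_{j\alpha}$, which form a fixed finite family in $\cO_j$. By induction, $g_j$ has $O(p^{mh}(Dp^m)^{\kappa'})$ isolated zeros, where $\kappa'$ depends only on $h$. Summing over $Z$ completes the proof.
\end{proof}

\subsection{Forward orbits: counting cosets}\label{sec:forward}
We keep the assumption \eqref{eq:K}. Fix $X\hookrightarrow\cF$, a vector $f$ of equations for $X$, and integers $m$ and $r$. We consider a linear map $\ell:\Aff^r_K\to\Aff^n_K$, a point $k_0\in K^r$, a point $x_0\in B_m(K)$ with $\log x_0=\ell(k_0)$, and a basis $v_1,\dots,v_r$ of $K^r$ with $|\ell(v_i)|\le p^{-2}$. Write
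\[
k=k_0+\sum_iz_iv_i,\qquad\DD=\{|z|\le1\}\subset\Aff^r,\qquad\psi(k)=x_0+\exp\ell(k-k_0).
\]
Thus $\psi:\DD\to B_m$ satisfies $\log\circ\psi=\ell$. For a smooth curve $C\to\Aff^r$, the map $P\mapsto(P,\psi(P))$ is a section of an \'etale map. It therefore identifies the preimage of $\DD$ in $C^{an}$ with an open subspace of $Z_m(C,\ell)$.

We begin with a statement of Ax--Lindemann type.

\begin{prop}\label{prop:AL}
Let $V\subset\Aff^r_K$ be an irreducible variety, and let $Y$ be an irreducible component of the affinoid $V\cap\DD$ which has a $K$-point. If $\psi(Y)\subset X$, then $\psi(Y)$ lies in a coset contained in $X$.
\end{prop}

\begin{proof}
We induct on $h$. If $\ell(V)$ is finite, then it is a single closed point, which is $K$-rational, and $\psi(Y)$ is a point. This covers $h=0$. Otherwise take the data of Proposition \ref{prop:compare}, and let $X_j\hookrightarrow\cF_j$ be cut out by the entries of the $f_{j\alpha}$. By part (1) of that proposition, $q_j^{-1}(X_j)\subset X$.

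Let $y$ be a closed point of $Y$ lying on no other component of $V\cap\DD$. Choose an irreducible algebraic curve in $V$ through $y$ on which $\ell$ has infinite image, and let $C$ be its normalization. As in the proof of Theorem \ref{thm:bezout}, enlarge $C$ so that $\ell$ is finite, and take $m'\ge m$ large. Let $Z$ be a connected component of $Z_{m'+1}(C,\ell)$ containing a point above $(y,\psi(y))$. Then $f$ vanishes near that point, hence on all of $Z$.

Choose $\iota\in I_1(Z)$. We have $f(x_\iota)=0$. By Proposition \ref{prop:compare}(2), there is a $j$ with $f_{j\alpha}(q_jx_\iota)=0$ for all $\alpha$. Since $\iota$ is injective, the $f_{j\alpha}\circ q_j$ vanish on $Z$, and so $q_j\psi(y)\in X_j$.

Such points $y$ are Zariski-dense in the irreducible space $Y$. Hence $q_j\psi(Y)\subset X_j$ for a single $j$. The map $q_j\psi$ has the same form as $\psi$, so by induction $q_j\psi(Y)$ lies in a coset contained in $X_j$. Its preimage under $q_j$ is the required coset.
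\end{proof}

Now let $H\ge3$ and assume that $|k_0|\le pH$ and $|v_i|\le pH$ for all $i$. Put
\[
S=\{k\in\Q^r:\ k\text{ has height}\le H,\ \ |z(k)|\le1/p,\ \ \psi(k)\in X\}.
\]

\begin{lemma}\label{lem:hypersurface}
There are constants $c_1=c_1(\cF,f,m,r)$ and $\kappa_1=\kappa_1(h,r)$ with the following property. Let $V\subset\Aff^r_K$ be irreducible, of dimension $\delta\ge1$ and degree at most $D$. Then $V\cap\DD$ has at most $D$ irreducible components. For each component $Y$ with $\psi(Y)\not\subset X$, the set $S\cap Y$ lies on a hypersurface of degree at most $c_1(D\log H)^{\kappa_1}$ which does not contain $V$.
\end{lemma}

\begin{proof}
Invertible $R$-linear changes of the coordinates $z$ preserve our hypotheses. By (N) we may assume that $(z_1,\dots,z_\delta)$ defines a finite map from $V\cap\DD$ to the unit $\delta$-polydisc. Its generic degree is at most $D$ by B\'ezout's theorem. All components have dimension $\delta$, so there are at most $D$ of them.

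\emph{Step 1: an equation of controlled degree.} Choose an entry of $f$ whose pullback $\phi$ under $\psi$ is nonzero on $Y$. Let $\Phi\in K\langle z_1,\dots,z_\delta\rangle$ be the norm of $\phi|_Y$, scaled to have Gauss norm $1$. Since $\phi$ divides $\Phi$ in $\cO(Y)$, the function $\Phi$ vanishes on $S\cap Y$. Let $\Delta$ be the total degree of the polynomial $\Phi\bmod\pi$. If $\Delta=0$, then $\Phi$ is a unit and $S\cap Y$ is empty. Otherwise, after a linear change of $z_1,\dots,z_\delta$, the monomial $z_\delta^\Delta$ occurs in $\Phi\bmod\pi$. Then $\Phi$ is distinguished of degree $\Delta$ in $z_\delta$.

Write $z'=(z_1,\dots,z_{\delta-1})$. Choose $a\in R^{\delta-1}$ such that $Y$ is \'etale over the $\delta$-polydisc above all but finitely many points of the disc $z'=a$. Let $Y'$ be the normalization of the one-dimensional part of $Y\cap\{z'=a\}$. Up to a constant, $\Phi(a,z_\delta)$ is the norm of $\phi|_{Y'}$, because the two agree on the \'etale locus. So $\phi$ has exactly $\Delta$ zeros on $Y'$, all isolated.

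The variety $V\cap\{z'=a\}$ has at most $D$ one-dimensional components, each of degree at most $D$. The space $Y'$ is a union of connected components of the preimages of $\DD$ in their normalizations. Theorem \ref{thm:bezout} therefore gives
\[
\Delta\le D\,c_0(Dp^m)^{\kappa_0}.
\]

\emph{Step 2: division.} On $Y$, each $z_i$ with $i>\delta$ satisfies a monic polynomial of degree at most $D$ over $R\langle z_1,\dots,z_\delta\rangle$. Dividing by these polynomials and then by $\Phi$, we see that every $P\in K\langle z\rangle$ agrees on $S\cap Y$ with a convergent series
\begin{equation}\label{eq:expansion}
\sum_{\beta,\alpha}a_{\beta\alpha}\,z^\beta(z')^\alpha,\qquad|a_{\beta\alpha}|\le\|P\|.
\end{equation}
Here $\|P\|$ is the Gauss norm, $\alpha$ runs over $\Z_{\ge0}^{\delta-1}$, and $z^\beta$ runs over a fixed set of at most $B=\Delta D^r$ monomials in $z_\delta,\dots,z_r$.

\emph{Step 3: the determinant.} Choose $\delta$ of the original coordinates $k_i$ which are algebraically independent on $V$. Let $d\ge 1$ be an integer, and let $P_1,\dots,P_\mu$ be the $\mu=d^\delta$ monomials in these coordinates with all exponents less than $d$. Then $\|P_i\|\le(pH)^{\delta d}$. Given $s_1,\dots,s_\mu\in S\cap Y$, put $\Theta=\det(P_i(s_j))\in\Q$.

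If $\Theta\ne0$, clearing denominators in each column produces a nonzero integer of archimedean size at most $\mu!\,H^{\delta d\mu}$. As $\mu\le H^{\delta d}$, we get
\[
|\Theta|\ge H^{-2\delta d\mu}.
\]
On the other hand, let $\tau$ be a positive integer with $B\tau^{\delta-1}\le\mu/2$. Among any $\mu$ distinct pairs $(\beta,\alpha)$, at least $\mu/2$ have $\alpha$ of total degree at least $\tau$. Expand $\Theta$ by \eqref{eq:expansion} and the Cauchy--Binet formula. Since $|z(s_j)|\le1/p$, this gives
\[
|\Theta|\le(pH)^{\delta d\mu}\,p^{-\tau\mu/2}.
\]
The two bounds are incompatible if $p^{\tau/2}>(pH^3)^{\delta d}$. The least such $\tau$ is $O(d\log H)$. The condition $B\tau^{\delta-1}\le d^\delta/2$ then holds for some $d=O(B(\log H)^{\delta-1})$.

For this $d$ all the determinants $\Theta$ vanish. Hence a nontrivial linear combination of the $P_i$ vanishes on $S\cap Y$. It has degree at most $\delta d$ and does not vanish on $V$.
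\end{proof}

\begin{prop}\label{prop:local}
The set $\psi(S)$ is covered by at most $c_2(\log H)^{\kappa_2}$ cosets contained in $X$, where $c_2=c_2(\cF,f,m,r)$ and $\kappa_2=\kappa_2(h,r)$.
\end{prop}

\begin{proof}
Let $N_\delta(D)$ be the largest number of such cosets needed to cover $\psi(S\cap V)$, as $V$ runs over irreducible varieties of dimension $\delta$ and degree at most $D$. Clearly $N_0(D)\le1$.

Let $\delta\ge1$ and consider a component $Y$ of $V\cap\DD$ which meets $S$. If $\psi(Y)\subset X$, then one coset suffices for $Y$, by Proposition \ref{prop:AL}. Otherwise, by Lemma \ref{lem:hypersurface} and B\'ezout's theorem, $S\cap Y$ lies on a variety of pure dimension $\delta-1$ and total degree at most $D'=c_1D(D\log H)^{\kappa_1}$. Thus
\[
N_\delta(D)\le D+DD'\,N_{\delta-1}(D').
\]
Iterating $r$ times bounds $N_r(1)$ as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
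Here $K/\Q_p$ is finite. A quotient map $q$ sends $\Gamma^{div}(H)$ into $(q\Gamma)^{div}(H)$. The data in Proposition \ref{prop:division} do not depend on $\Gamma$. It therefore suffices to cover $X(L)\cap\Gamma^{div}(H)$, for a fixed finite extension $L/K$.

The compact group $\cF(L)$ lies in some $B_m$, and it is a finite union of classes modulo its subgroup $\{|x|\le p^{-3}\}$. Fix a class containing a point $x_0\in X(L)\cap\Gamma^{div}(H)$. Put $\ell(k)=\sum k_i\log\gamma_i$, and choose $k_0\in\Q^r$ of height at most $H$ with $\ell(k_0)=\log x_0$.

Now replace $K$ by a fixed extension of $L$ satisfying \eqref{eq:K}. Let $v_1,\dots,v_r$ be a basis of the $R$-lattice
\[
\mathfrak L=\{v\in K^r:\ |v|\le pH,\ |\ell(v)|\le p^{-2}\}.
\]
Let $x\in X(L)\cap\Gamma^{div}(H)$ lie in the class of $x_0$, and write $\log x=\ell(k)$ with $k$ of height at most $H$. Then $|k-k_0|\le H$ and $|\ell(k-k_0)|\le p^{-3}$, so $k-k_0\in p\mathfrak L$. Moreover $x=\psi(k)$. Hence $x\in\psi(S)$, and Proposition \ref{prop:local} applies. Neither its constants nor the number of classes depend on the $\gamma_i$.
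\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
The preimage in $\Z^r$ of a coset contained in $X$ is either empty or a translate of a subgroup, and it lies in $\Sigma$. It has rank at most $a$, and so has at most $(2H+1)^a$ points in $[-H,H]^r$. Theorem \ref{thm:main} gives the upper bound. A single translate of rank $a$ gives the lower bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
We use interpolation as in \cite[Proposition 2.11]{Serban}, but at consecutive integers. Fix $0\ne\alpha\in p^2\Z_p$. The map $a\mapsto[a]\alpha$ is a bijection $\Z_p\to\alpha\Z_p$ which multiplies distances by $|\alpha|$. Put $\Pi_j(T)=\prod_{0\le i<j}(T-[i]\alpha)$, with ordinary subtraction. The valuation $e_j$ of $\Pi_j([j]\alpha)$ equals $jv_p(\alpha)+v_p(j!)=O(j)$.

Set $\varphi_1=0$ and $m_0=m_1=0$. Given $\varphi_{j-1}\in T\Z_p[T]$ with $j\ge2$, write $\varphi_{j-1}([j]\alpha)=[a]\alpha$. Choose $m_j\equiv a\bmod p^{e_j}$ with $0<m_j\le p^{e_j}$. There is then a $b_j\in\Z_p$ such that $\varphi_j=\varphi_{j-1}+b_j\Pi_j$ takes the value $[m_j]\alpha$ at $[j]\alpha$. The $\varphi_j$ converge to a series $\varphi\in T\Z_p[[T]]$ with $\varphi([j]\alpha)=[m_j]\alpha$ for all $j\ge0$.

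Let $X$ be the product of $s$ copies of the graph of $\varphi$, and let $\Gamma=(\Z\alpha)^{2s}$. Since $\log m_j=O(j)$ for $j\geq 2$, we have $\#(X\cap\Gamma^{div}(H))\gg(\log H)^s$.

A coset of positive dimension contains $x_0+\exp(\tau v)$ for some $v\ne0$ and all small $\tau$. If $X$ contained one, then projecting to a suitable factor would give $\log\varphi(T)=a\log T+b$ on a small disc, with $a,b\in\Cp$. The identity would then hold on the whole open unit disc. The values at $j=0,1$ force $a=b=0$, which contradicts $m_2\ne0$.
\end{proof}

\section{Sparsity of classical weights on $p$-adic families}\label{sec:families}

\subsection{$p$-adic weights}
Let $\mathbf T$ be a torus over $\Q_p$, and let $\mathbb G$ be the quotient of a compact open subgroup of $\mathbf T(\Q_p)$ by a closed subgroup. After enlarging $R$, the generic fibre of the weight space $\Spf\Lambda$, where $\Lambda=R[[\mathbb G]]$, is a finite union of copies of that of $\Gm^n$. On each copy the logarithm sends a character $\chi$ to its derivative $d\chi\in\Hom(\Lie\mathbb G,\Cp)$.

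A weight $\chi$ is \emph{locally algebraic} if it agrees near the identity with an algebraic character of $\mathbf T$, which we call its \emph{algebraic part}. Equivalently, $d\chi$ lies in the lattice
\[
\Xi=X^*(\mathbf T)\cap\Hom(\Lie\mathbb G,\Cp)\subset X^*(\mathbf T)\otimes\Cp.
\]
Fix a basis $\xi_1,\dots,\xi_r$ of $\Xi$, and use it to measure the size of algebraic parts. Enlarging $K$, choose $\gamma_i\in\Gm^n(K)$ with $\log\gamma_i=\xi_i$. The locally algebraic weights whose algebraic part has size at most $H$ then lie in $\Gamma^{div}(H)$, whatever their nebentypus.

\subsection{Linear families in the support of a Hida family}
The nearly ordinary Hecke algebras constructed by Hida, for $\mathrm{GL}_2$ over a number field \cite{Hida94} and for inner forms of $\mathrm{GL}_N$ \cite{Hida98}, are finite over such a ring $\Lambda$. Their classical points have locally algebraic weights. We use only these two properties, so Corollary \ref{cor:weightsintro} follows from the next statement.

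\begin{theorem}\label{thm:weights}
Let $\cZ$ be a geometrically irreducible component, of dimension $d$, of the support of a finite $\Lambda$-module. Let $\Sigma\subset\Xi$ be the set of algebraic parts of its locally algebraic points, and suppose that $\Sigma\ne\emptyset$. Let $a$ be the largest rank of $\Xi\cap\Lie\mathcal T$, where $\chi\mathcal T$ runs over the translates of formal subtori by locally algebraic weights which are contained in $\cZ$. Then:
\begin{enumerate}
\item The elements of $\Sigma$ of size at most $H$ lie on $O((\log H)^\kappa)$ translates of subgroups of $\Xi$. Each of these is the set of algebraic parts on a coset contained in $\cZ$.
\item Their number $N(H)$ satisfies $H^a\ll N(H)\ll H^a(\log H)^\kappa$ as $H\to\infty$.
\item We have $a\le d$. If $a=d$, then $\cZ=\chi\mathcal T$ for a locally algebraic weight $\chi$ and a formal subtorus $\mathcal T$ whose Lie algebra is spanned over $\Cp$ by algebraic characters.
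\end{enumerate}
\end{theorem}

\begin{proof}
Apply Theorem \ref{thm:main} to $\cZ$, and discard the cosets containing no locally algebraic weight. Each remaining coset has the form $\chi\mathcal T$ with $\chi$ locally algebraic. Its logarithm is all of $d\chi+\Lie\mathcal T$, where Lie algebras are taken over $\Cp$. The algebraic parts on it are therefore exactly $d\chi+(\Xi\cap\Lie\mathcal T)$. This proves (1), and (2) follows as in Corollary \ref{cor:count}.

Linearly independent elements of $\Xi$ remain independent over $\Cp$. So the rank of $\Xi\cap\Lie\mathcal T$ is at most $\dim\mathcal T$, which is at most $d$. If both inequalities are equalities, then $\Xi\cap\Lie\mathcal T$ spans $\Lie\mathcal T$, and $\chi\mathcal T=\cZ$ by irreducibility.
\end{proof}

For example, over a quartic CM field the algebraic parts of cuspidal cohomological weights for $\mathrm{SL}_2$ lie in a lattice of rank two. Unless a nearly ordinary family realizes a whole arithmetic progression of algebraic parts in its support, it has classical points in only $O((\log H)^\kappa)$ of the roughly $H^2$ such weights of size at most $H$. This counts all $p$-power levels together.

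\subsection{Further questions}
The constant $c$ in Theorem \ref{thm:main} rests on Noetherianity and compactness, and we have not made it explicit. Nor have we optimized $\kappa$. Proposition \ref{prop:sharp} shows that no single exponent works for all $h$ and $r$, and it is natural to ask whether $O(\log H)$ is the true bound for curves in $\Gm^2$ when $r=2$.

On the automorphic side, Theorem \ref{thm:weights} reduces the growth of classical weights, up to logarithmic factors, to the question of which cosets lie in the support. The conjectures of \cite{CM,APS} suggest that positive-dimensional families of classical forms in positive defect arise from functoriality. Deciding this requires information about the Hecke algebra beyond its finiteness over $\Lambda$.

\begin{thebibliography}{BGKT10}

\bibitem[APS08]{APS} A.~Ash, D.~Pollack and G.~Stevens, \emph{Rigidity of $p$-adic cohomology classes of congruence subgroups of $\mathrm{GL}(n,\Z)$}, Proc. Lond. Math. Soc. \textbf{96} (2008).

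\bibitem[BGKT10]{BGKT} R.~Benedetto, D.~Ghioca, P.~Kurlberg and T.~Tucker, \emph{A gap principle for dynamics}, Compos. Math. \textbf{146} (2010).

\bibitem[Ber20]{Berger} L.~Berger, \emph{Rigidity and unlikely intersections for formal groups}, Acta Arith. \textbf{195} (2020), 305--312.

\bibitem[BCN]{BCN} G.~Binyamini, R.~Cluckers and D.~Novikov, \emph{Point counting and Wilkie's conjecture for non-archimedean Pfaffian and Noetherian functions}, arXiv:2009.05480.

\bibitem[BK]{BK} G.~Binyamini and F.~Kato, \emph{Rational points of rigid analytic sets: a Pila--Wilkie type theorem}, arXiv:2203.10530.

\bibitem[BN17]{BN} G.~Binyamini and D.~Novikov, \emph{Wilkie's conjecture for restricted elementary functions}, Ann. of Math. \textbf{186} (2017).

\bibitem[BNZ]{BNZ} G.~Binyamini, D.~Novikov and B.~Zak, \emph{Wilkie's conjecture for Pfaffian structures}, arXiv:2202.05305.

\bibitem[BP89]{BP} E.~Bombieri and J.~Pila, \emph{The number of integral points on arcs and ovals}, Duke Math. J. \textbf{59} (1989), 337--357.

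\bibitem[BGR84]{BGR} S.~Bosch, U.~G\"untzer and R.~Remmert, \emph{Non-Archimedean analysis}, Grundlehren Math. Wiss. 261, Springer, 1984.

\bibitem[CM09]{CM} F.~Calegari and B.~Mazur, \emph{Nearly ordinary Galois deformations over arbitrary number fields}, J. Inst. Math. Jussieu \textbf{8} (2009).

\bibitem[CCL15]{CCL} R.~Cluckers, G.~Comte and F.~Loeser, \emph{Non-archimedean Yomdin--Gromov parametrizations and points of bounded height}, Forum Math. Pi \textbf{3} (2015), e5.

\bibitem[DR79]{DR} B.~Dwork and P.~Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. \textbf{256} (1979).

\bibitem[Fon82]{Fontaine} J.-M.~Fontaine, \emph{Sur certains types de repr\'esentations $p$-adiques du groupe de Galois d'un corps local; construction d'un anneau de Barsotti--Tate}, Ann. of Math. \textbf{115} (1982).

\bibitem[Hid94]{Hida94} H.~Hida, \emph{$p$-adic ordinary Hecke algebras for $\mathrm{GL}(2)$}, Ann. Inst. Fourier \textbf{44} (1994).

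\bibitem[Hid98]{Hida98} H.~Hida, \emph{Automorphic induction and Leopoldt type conjectures for $\mathrm{GL}(n)$}, Asian J. Math. \textbf{2} (1998).

\bibitem[Lau84]{Laurent} M.~Laurent, \emph{\'Equations diophantiennes exponentielles}, Invent. Math. \textbf{78} (1984).

\bibitem[McQ95]{McQuillan} M.~McQuillan, \emph{Division points on semi-abelian varieties}, Invent. Math. \textbf{120} (1995).

\bibitem[Mon81]{Monsky} P.~Monsky, \emph{On $p$-adic power series}, Math. Ann. \textbf{255} (1981).

\bibitem[Ser21]{SerbanMM} V.~Serban, \emph{On $p$-adic versions of the Manin--Mumford conjecture}, Int. Math. Res. Not., published online 2021, rnab136.

\bibitem[Ser23]{Serban} V.~Serban, \emph{Unlikely intersections on the $p$-adic formal ball}, Res. Number Theory \textbf{9} (2023), article 34. Numbering follows arXiv:2107.06610.

\bibitem[Tat67]{Tate} J.~Tate, \emph{$p$-divisible groups}, Proc. Conf. Local Fields (Driebergen, 1966), Springer, 1967, 158--183.

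\end{thebibliography}
\end{document}
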